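\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\defn}[1]{\textit{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\title{Disjoint paths with prescribed gains in any finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05C38, 05C83, 05C85, 68Q27}
\keywords{disjoint paths, gain graph, vital linkage, fixed-parameter algorithm}
\begin{document}
\begin{abstract}
Let the two directions of every edge of a graph carry labels from a finite group $\Gamma$.
We give an algorithm that finds $k$ vertex-disjoint paths with prescribed ends and
prescribed products of labels, or reports that there are none, in time $f(k,|\Gamma|)\,n^2$
with $f$ computable. The group need not be abelian. For finite abelian groups this improves
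algorithms of Huynh and of Liu and Yoo. The main step is a vital linkage theorem for
group-labelled graphs, which we prove without the graph minor structure theorem.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a finite group written multiplicatively. Graphs are finite and undirected
and may have parallel edges. A \defn{$\Gamma$-labelled graph} has a label in $\Gamma$ on
each of the two directions of every edge. We assume no relation between these two labels.
The labelling is \defn{oriented} if they are always inverse and \defn{unoriented} if they
are always equal. The \defn{gain} $\gamma(Q)$ of a path $Q$, traversed in a given direction,
is the product of its labels in order. A one-vertex path has gain $1$. The \defn{size} of
$G$ is $n\coloneqq|V(G)|+|E(G)|$.

A \defn{linkage} is a family of vertex-disjoint paths, each with a direction. We identify it
with its union. Its \defn{pattern} lists the first vertex, last vertex and gain of each
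path. These vertices are the \defn{terminals}, and the number of paths is the \defn{order}.
A linkage \defn{realizes} its pattern, and linkages with the same pattern are
\defn{equivalent}.

\begin{theorem}\label{thm:main}
There are a computable function $f$ and a deterministic algorithm with the following
property. Given a finite group $\Gamma$, a $\Gamma$-labelled graph $G$ of size $n$ and a
pattern of order $k$, the algorithm finds a realization or reports that there is none, in
time $f(k,|\Gamma|)\cdot|V(G)|\cdot n$.
\end{theorem}

In particular one can prescribe the lengths of the paths modulo an integer, or require the
word read along each path to be accepted by a given permutation automaton. After duplicate
edges are discarded, the time for fixed $k$ and $\Gamma$ is $O(|V(G)|^3+|E(G)|)$.

A linkage in $G$ is \defn{vital} if it contains every vertex and no other linkage is
equivalent to it. The algorithm rests on the following theorem.

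\begin{theorem}\label{thm:vital}
If a $\Gamma$-labelled graph has a vital linkage of order $k$, then its treewidth is at most
a computable function of $k$ and $|\Gamma|$.
\end{theorem}

Unless $\mathrm P=\mathrm{NP}$, Theorem~\ref{thm:main} does not extend to finite monoids.
Labels in the multiplicative monoid $\{0,1\}$ encode the directed two paths
problem~\cite{FHW}. Nor can $f$ be polynomial in $|\Gamma|$, since a cyclic group of order
$|V(G)|$ encodes Hamiltonian paths with $k=1$. We do not reach the almost-linear time known
for the trivial group~\cite{KPS}, and we give no explicit bound on $f$.

\subsection*{Related Work}
For the trivial group, Robertson and Seymour~\cite{RSXIII} gave a cubic algorithm.
Kawarabayashi, Kobayashi and Reed~\cite{KKR} made it quadratic, and Korhonen, Pilipczuk and
Stamoulis~\cite{KPS} made it almost linear. Kawarabayashi, Reed and Wollan~\cite{KRW}
treated parity conditions.

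The closest result is that of Huynh~\cite[Theorem~1.1]{Huynh}, which goes back to his 2009
thesis. It treats oriented labellings in a fixed finite abelian group. Its exponent depends
on $\Gamma$ and $k$, and the algorithm is nonuniform. For unoriented labellings in an abelian
group, Liu and Yoo~\cite{LiuYoo} obtain time $O(|V(G)|^8+|E(G)|)$. They also allow infinite
abelian groups with boundedly many forbidden gains, which we do not cover. For oriented
labellings in an arbitrary group, Kawase, Kobayashi and Yamaguchi~\cite{KKY} find one path
avoiding two given gains. We know of no earlier polynomial algorithm that prescribes the
gain in an arbitrary fixed finite group, even for $k=1$.

For the trivial group Theorem~\ref{thm:vital} is due to Robertson and Seymour~\cite{RSXXI}.
Their proof and the shorter one of Kawarabayashi and Wollan~\cite{KW} use the structure
theorem for graphs excluding a minor. Cavallaro, Gorsky, Kreutzer, Thilikos and
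Wiederrecht~\cite{CGKTW} recently obtained the bound $2^{\operatorname{poly}(k)}$. Our proof
uses neither the structure theorem nor the case of the trivial group, but it gives no
comparable bound.

The algorithm follows the division into complete minors and flat walls of~\cite{RSXIII}.
Our treatment of complete minors adapts the plan of~\cite[Section~7]{Huynh}, which builds on
Geelen and Gerards~\cite{GG}. The last step is recursive understanding~\cite{GKMW,LRSZ}.
Other borrowed ideas are credited where they are used.

\subsection*{Outline of the paper}
Section~\ref{sec:exchange} shows that many independent reroutings can be combined so that
their effects on the gains cancel. Section~\ref{sec:bad} packs and covers paths whose gain
lies outside a subgroup. Section~\ref{sec:clique} applies this to graphs with a large
complete minor. Section~\ref{sec:vital} proves Theorem~\ref{thm:vital}, using Higman's lemma
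in place of routing on a surface. Section~\ref{sec:flat} finds an irrelevant edge in a flat
wall, and Section~\ref{sec:algorithm} assembles the algorithm.

\section{Exchanging parts of a linkage}\label{sec:exchange}
From now on $\Gamma$ has an involution $*$ with $(gh)^*=h^*g^*$, and reversing an edge
applies $*$ to its label. Reversing a path then applies $*$ to its gain. This loses no
generality. Replace $\Gamma$ by $\Gamma\times\Gamma$ with $(g,h)^*\coloneqq(h^{-1},g^{-1})$.
A direction with label $g$, whose opposite has label $h$, receives the label $(g,h^{-1})$.
In Theorem~\ref{thm:main} try all second coordinates of the target gains. We discard loops,
and keep only one of several parallel edges with the same labels.

\defn{Bounded} means at most a computable function of $\Gamma$ and the parameters of the
statement at hand. \defn{Many} means more than a bound chosen large enough for the rest of
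the argument. \defn{Linear} and \defn{quadratic} time mean a bounded multiple of $n$ and of
$|V(G)|\cdot n$. A graph is \defn{$(s,c)$-unbreakable} if no separation of order at most $c$
has more than $s$ vertices strictly on each side.

We use two algorithmic facts. Ordinary disjoint paths and models of a fixed minor can be
found in quadratic time~\cite{KKR,KPS}. Realizability of a fixed pattern is expressible in
monadic second-order logic, by quantifying over the paths and the gains of their initial
segments. So, given a tree decomposition of bounded width, a realization can be found in
linear time~\cite{Courcelle,ALS}.

Let $Z_1,\ldots,Z_m$ be disjoint sets of equal size in a linear order, each listed
increasingly. The sequence is \defn{homogeneous} if the comparison between the $a$th entry
of $Z_i$ and the $b$th entry of $Z_j$ is the same for all $i<j$. By Ramsey's theorem, among
many disjoint sets of bounded size there is a long homogeneous sequence. We may also require
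any bounded amount of further data to agree on its members.

\begin{lemma}\label{lem:blocks}
The union of a homogeneous sequence $Z_1,\ldots,Z_m$ with $m\ge3$ splits into \defn{blocks}
lying in disjoint intervals. Each block consists of the entries in a fixed set of positions.
Within a block the entries of each $Z_i$ are consecutive, and these \defn{clusters} occur in
the order $1,\ldots,m$ or its reverse.
\end{lemma}
\begin{proof}
Take positions $a<b$. Suppose that some $b$th entry precedes some $a$th entry. Then the
$b$th entry of $Z_i$ precedes the $a$th entry of $Z_j$ either for all $i<j$ or for all $i>j$.
So the two sequences interleave in clusters, both increasing or both decreasing.
Interleaving is an equivalence relation whose classes are intervals of positions. These
classes give the blocks.
\end{proof}

Suppose there are disjoint intervals $I_1,\ldots,I_m$ such that, for every $i$, the entries
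of $Z_i$ in two given positions lie in $I_i$. Then these positions belong to one block.

Let $P$ be a linkage. Choose $r$ disjoint subpaths of $P$, called \defn{tracks}, and direct
each arbitrarily. A \defn{slab} consists of one subpath of each track. A \defn{detour} for a
slab consists of $r$ disjoint paths from its first vertices to its last vertices, in any
pairing, that meet $P$ only within the slab.

\begin{lemma}\label{lem:exchange}
Suppose $m\ge r!\,|\Gamma|^r$ disjoint slabs occur in the same order on every track and have
pairwise disjoint detours. Then replacing some nonempty set of these slabs by their detours
gives a linkage equivalent to $P$.
\end{lemma}
\begin{proof}
Follow the tracks from the start of slab $j$ to the start of the next slab, or to the end of
slab $j$ if $j=m$. The gains define an element $a_j$ of the wreath product $\Gamma\wr S_r$.
Using the detour instead gives a permutation and gains, and hence an element $b_j$. Two of
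the $m+1$ elements $(b_1\cdots b_j)(a_1\cdots a_j)^{-1}$ are equal. Thus
$b_{i+1}\cdots b_j=a_{i+1}\cdots a_j$ for some $i<j$. Using detours $i+1,\ldots,j$ preserves
the ends and the gain of every track.
\end{proof}

An \defn{$r$-piece} is a subgraph induced by the vertices of at most $r$ subpaths of $P$.
The sweep in the next proof is the argument for rigid linkages in~\cite{RSXXI}.

\begin{lemma}\label{lem:pieces}
If $P$ is vital and has order at most $k$, then the number of disjoint $r$-pieces of
pathwidth greater than $r$ is bounded in terms of $\Gamma,k,r$.
\end{lemma}
\begin{proof}
Suppose there are many. Order the vertices along $P$, one path after another, and regard
each subpath of each piece as a point. Pass to a homogeneous sequence in which corresponding
subpaths lie on the same path of $P$. The blocks span at most $r$ tracks, which we direct in
the order of their clusters. The clusters of each piece span a slab. The graph induced by
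the slab contains the piece, so it has pathwidth greater than $r$. By
Lemma~\ref{lem:exchange} it suffices to find in this graph a detour other than the slab itself.

Keep one current vertex on each track of the slab, starting with the first vertices. Call a
vertex \defn{later} if it follows the current vertex on its track. If the only edge from some
current vertex to a later vertex is its track edge, advance along that edge. If this sweep
reaches all the last vertices, it gives a path decomposition of width at most $r$. So it
stops earlier. Then the current vertex of each unfinished track has another edge to a later
vertex, necessarily on an unfinished track. These edges define a map on the unfinished
tracks. Switching tracks along the edges of one cycle of this map gives the detour.
\end{proof}

\section{Paths with gain outside a subgroup}\label{sec:bad}
In this section fix a labelled graph $G$, a set $A\subseteq V(G)$ and a subgroup
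$\Lambda=\Lambda^*$ of $\Gamma$. A path with distinct ends in $A$ is \defn{null} if its gain
lies in $\Lambda$, and \defn{bad} otherwise. This does not depend on its direction. A
\defn{ray} is a path $R$ starting in $A$, and its \defn{state} is the coset $\Lambda\gamma(R)$.

A \defn{leg} of a path $C$ is a ray that meets $C$ only in its last vertex, called its
\defn{foot}. An end of $C$ in $A$ is a one-vertex leg. For disjoint legs $p,q$, with the
foot of $p$ first, the \defn{ear} $pq$ follows $p$, then $C$, then $q$ backwards. If the
feet of $p,p'$ precede those of $q,q'$, then
\begin{equation}\label{eq:four}
 \gamma(pq)=\gamma(pq')\,\gamma(p'q')^{-1}\gamma(p'q).
\end{equation}
Cancelling the common part of two ears also gives the following rule.
\begin{itemize}
\item[(R)] Let $C$ be a ray with first vertex $o$ and with disjoint legs $p_1,p_2,p_3$ in
this order. Either $op_3$ or $p_2p_3$ is bad, or replacing the part of $C$ before the foot
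of $p_2$ by $p_2$ preserves the state of $C$.
\end{itemize}

\begin{lemma}\label{lem:tame}
Let $D_1,\ldots,D_m$ be disjoint connected subgraphs that each meet $A$, and let $R$ be a
bad path. In quadratic time one can find a bad path in $R\cup D_1\cup\dots\cup D_m$ that
meets at most three of the $D_i$.
\end{lemma}
\begin{proof}
Let $o,o'$ be the ends of $R$. If $R$ meets four of the subgraphs, they contain legs
$p_1,\ldots,p_4$ in this order. By~\eqref{eq:four} one of $op_3$, $p_2p_3$ and $p_2o'$ is
bad. Each of these omits a segment of $R$ between two different subgraphs, so it has fewer
edges outside $\bigcup D_i$. Replace $R$ by this ear and repeat.
\end{proof}

For oriented labellings, sharper forms of the next lemma follow from the min--max theorems
of Chudnovsky et al.~\cite{CGGGLS} and Pap~\cite{Pap}. For unoriented abelian labellings
Wollan~\cite{Wollan} gave a polynomial bound.

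\begin{lemma}\label{lem:pack}
Given $j$ disjoint bad paths, in quadratic time one can find either $j+1$ disjoint bad paths
or a set $X$ of at most $33j$ vertices with the following property. From any bad path in
$G-X$ one can construct $j+1$ disjoint bad paths of $G$ in quadratic time.
\end{lemma}
\begin{proof}
We maintain $j$ disjoint paths called \defn{cores}, each with \defn{left} and \defn{right}
legs. All legs are disjoint and meet the cores only in their feet. Each side of a core has
either four legs or a single one-vertex leg. The core starts at the foot of a left leg and
ends at the foot of a right leg. Its left legs precede its right legs, and every ear from a
left leg to a right leg is bad. Initially the cores are the given paths, with their ends as legs.

A bad path $R$ avoiding the cores yields $j+1$ disjoint bad paths. Indeed, apply
Lemma~\ref{lem:tame} to the nontrivial legs without their feet. Each core then keeps a left
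and a right leg disjoint from the new $R$. So if a set of at most $33j$ vertices separates
$A$ from the cores, we return it as $X$. Otherwise take $33j+1$ disjoint rays that meet the
cores exactly in their last vertices.

We first move the legs away from most of these rays. The \defn{active part} of a leg is
initially the leg without its foot. Stop each ray at its first active vertex, if it has one.
Suppose three rays stop on one leg. Apply (R) to this leg. A bad ear avoids the cores, and we
are done. Otherwise reroute the leg along the second ray, and let its active part now start
where that ray stops. The state of the leg is unchanged. Active parts only shrink and
stopping points only advance, so the process takes linear time. At the end at most two rays
stop on each leg, and at most one more ends at its foot. There are at most $8j$ legs, so at
least $9j+1$ rays miss all of them. Ten of these are new legs of one core $C$.

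If the old and new legs of $C$ give two disjoint bad ears, we are done. Otherwise, by the
Helly property of intervals, some vertex $u$ of $C$ lies on all bad ears. By symmetry five
new legs $w_1,\ldots,w_5$ have their feet strictly before $u$, in this order. Let $\ell$ be
the first left leg. The ears $\ell w_5$ and $w_iw_5$ miss $u$, so they are null. For a right
leg $q$ the ear $\ell q$ is bad, so the foot of $q$ is not before $u$. By~\eqref{eq:four}
the ear $w_iq$ is bad for $i\le4$. Make $w_1,\ldots,w_4$ the left legs and start the core at
the foot of $w_1$. The core is now shorter, so there are at most $|V(G)|$ rounds.
\end{proof}

A vertex is \defn{tied} if it lies in $A$ or has a \defn{fan}, meaning three rays that end
at it and are otherwise disjoint. A \defn{potential} on $B\subseteq V(G)$ assigns a right
coset $\omega(v)$ of $\Lambda$ to each $v\in B$. A path $Q$ from $u\in B$ to $v\in B$ is
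\defn{consistent} if $\omega(u)\gamma(Q)=\omega(v)$.

\begin{lemma}\label{lem:potential}
Let $B$ be the set of tied vertices. Each component of $G-B$ has at most two neighbours.
In quadratic time one can compute $B$ and a potential on $B$ that equals $\Lambda$ on $A$,
such that any inconsistent path can be turned into a bad path in quadratic time.
\end{lemma}
\begin{proof}
A component with three neighbours contains a vertex $v$ with three otherwise disjoint paths
to them. Deleting two vertices other than $v$ leaves one of these paths intact, and its tied
end can still reach $A$. So $v$ is tied by Menger's theorem, a contradiction.

Compute a fan for each $v\in B\setminus A$, and let $\omega(v)$ be the state of one of its
rays. If two rays of a fan have different states, then one of them forms a bad path with the
third. So assume this does not happen.

An inconsistent path contains an inconsistent subpath $Q$, from $u$ to $v$ say, with no
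internal vertex in $B$. Take the one-vertex ray at $u$ if $u\in A$, and otherwise a ray of
the fan of $u$ that avoids $v$. This ray misses the interior of $Q$, since the component
containing that interior has only the neighbours $u,v$. Together they form a ray $C$ to $v$
whose state is not $\omega(v)$. If $v\in A$, then $C$ is bad.

Otherwise consider the fan of $v$. If one of its rays meets $C$ only at $v$, it forms a bad
path with $C$, since it forms a null path with another ray of the fan. In the remaining case
the fan contains three disjoint legs of $C$ with feet before $v$. Rule (R) gives a bad path,
or a ray to $v$ with the same state as $C$ and fewer edges outside the fan. Repeat.
\end{proof}

\section{Complete minors}\label{sec:clique}
A \defn{hub of order $N$} in a labelled graph $G'$ consists of a subgroup $\Lambda=\Lambda^*$,
a set $B$ with a potential $\omega$, and disjoint connected vertex sets $H_1,\ldots,H_N$,
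called \defn{hub sets}. We require the following.
\begin{enumerate}
\item Each component of $G'-B$ has at most two neighbours, and every path with both ends in
$B$ is consistent.
\item Each $H_i$ meets $B$ and contains disjoint connected sets $H_i^-$ and $H_i^+$, both
adjacent to every other hub set.
\item There are $u_i\in H_i^-$ and $v_i\in H_i^+$ joined by $|\Lambda|$ paths of distinct
gains whose interiors lie in $H_i\setminus(H_i^-\cup H_i^+)$. These paths form the
\defn{gadget} of $H_i$.
\end{enumerate}

\subsection{Finding a hub}
Fix an integer $s\ge0$, and let $F$ be a graph of maximum degree at most three. A
\defn{$\Lambda$-model} of $F$ represents its vertices by distinct vertices of $G$. It
represents each edge $uv$ by a union of $|\Lambda|$ paths from $u$ to $v$, one of each gain
in $\Lambda$ and each with more than $s$ vertices. The subgraphs representing different
edges meet only in common ends. The first lemma is in the spirit of Thomassen~\cite{Thomassen}.

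\begin{lemma}\label{lem:neutral}
For all $F$ and $s$ there is a bounded $t$ such that a model of $K_t$ in $G$ yields a
$\{1\}$-model of $F$ in linear time.
\end{lemma}
\begin{proof}
Group the branch sets into fours. In the first set of group $i$ choose a vertex $z_i$ with
three otherwise disjoint paths to the other three sets. This gives three disjoint connected
\defn{arms} adjacent to $z_i$. For $i<j$ and $a,b\in\{1,2,3\}$, fix a path from $z_i$ to
$z_j$ through arm $a$ of $i$ and arm $b$ of $j$. By Ramsey's theorem we may assume that its
gain $g_{ab}$ does not depend on $i,j$.

Subdivide each edge of $F$ at least $s+1$ times. Number the edge ends from $\{1,2,3\}$ so
that the ends at a common vertex differ and the two ends of each edge differ. The
subdivision makes a greedy choice possible. Place the vertices at groups whose indices are
far apart. Consider an edge from group $i$ to group $j>i$ with end numbers $a\ne b$. Route
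it through $|\Gamma|-1$ private intermediate groups in increasing order, always leaving by
arm $a$ and arriving by arm $b$. Its gain is $g_{ab}^{|\Gamma|}=1$.
\end{proof}

\begin{lemma}\label{lem:hub}
For all $z,y$ there is a bounded $a$ such that for every $s$ there is a bounded $t$ with the
following property. Suppose $G$ has a $K_t$ minor and $T\subseteq V(G)$ has at most $z$
vertices. Then there is $X\supseteq T$ with $|X|\le a$ such that $G-X$ has a hub of order
$y(|X|+1)$ whose hub sets each have more than $s$ vertices. If $G$ is $(s,a+2)$-unbreakable,
then $X$ and the hub can be found in quadratic time.
\end{lemma}
\begin{proof}
Given a graph $F'$ of maximum degree at most three, we construct $F$ and $a$ independently
of $s$. From a $\Lambda$-model of $F$ we obtain either the conclusion or a $\Lambda'$-model
of $F'$ with $\Lambda'\supsetneq\Lambda$. The subgroup can grow fewer than $|\Gamma|$ times.
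So it suffices to iterate the construction $|\Gamma|$ times, take the largest $a$, and start
from Lemma~\ref{lem:neutral}.

Replace each edge of $F'$ by a chain of $2|\Gamma|$ digons, with an ordinary edge before and
after each digon. Subdivide one side of each digon twice and call its middle edge
\defn{special}. Direct the special edges of a chain alternately forwards and backwards. Call
the result $F''$. Let $p$ be $|\Gamma|$ times the number of special edges, and put
$x\coloneqq33p$ and $a\coloneqq z+4x$.

Choose a graph $J$ of maximum degree three with $4a+3$ specified leaves, called
\defn{ports}, such that $J$ minus its ports is connected. We require that, for each
injection from the ends of the special edges to the ports, $J$ contains a subdivision of
$F''$ minus its special edges with those ends at those ports. To build $J$, take one copy
for each injection and join each port to its counterparts by a tree.

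The graph $F$ has $z+4(2x+1)$ copies $J_l$ of $J$, and $4a+y(a+1)+4$ further vertices called
\defn{centres}. Each port is joined by an edge to a private tree, and each centre to three
private trees. Every two of these trees are joined by an edge. Choose the trees so that the
maximum degree is three.

Take a $\Lambda$-model of $F$. Let $A_l$ be the set of ports of $J_l$. Obtain $G_l$ from $G$
by deleting the model of $J_l$ except for $A_l$. For each $l$ we maintain a family of
disjoint bad paths for $(G_l,A_l)$, initially empty.

Suppose some family reaches size $p$. Shorten its paths so that they have no internal port,
and keep $p/|\Gamma|$ of them with one gain $g\notin\Lambda$. Use these as the special edges
of a subdivision of $F''$ inside the model of $J_l$. Along each chain we may choose any
element of $\Lambda$ on every ordinary edge, and an optional factor $g$ or $g^*$ at every
digon. This gives every gain in $\Lambda'\coloneqq\langle\Lambda,g,g^*\rangle$, and hence a
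$\Lambda'$-model of $F'$.

Otherwise Lemma~\ref{lem:pack} enlarges a family or gives, for every $l$, a set
$X_l\subseteq V(G_l)$ with $|X_l|\le x$. Discard the copies whose models meet $T$. Each $X_l$
meets the models of at most $x$ other copies. So there are four copies such that none of
their sets $X_l$ meets the model of another of the four. Let $X$ be the union of $T$ and
these four sets. Call a tree \defn{spoiled} if $X$ meets the model of an edge with an end in
that tree. At most $4a$ trees are spoiled. Let $A$ be the set of centres with no spoiled
tree, and apply Lemma~\ref{lem:potential} to $(G-X,A)$.

Suppose all paths between tied vertices are consistent. Then each centre in $A$ gives a hub
set, as follows. Let $H_i^-$ and $H_i^+$ be the models of two of its trees. Add to them the
models of their edges to the chosen trees of later centres, without the far ends. The models
of the two edges from these trees to the centre complete $H_i$ and contain its gadget.

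Otherwise we obtain a bad path $R$ for $(G-X,A)$. For each of the four copies, join the model
of $J_l$ minus its ports to a private centre in $A$, through two unspoiled trees and one
port. This gives four disjoint connected subgraphs of $G-X$. By Lemma~\ref{lem:tame} we may
assume that $R$ misses one of them, and so lies in $G_l-X_l$. Each end of $R$ has a fan from
$A_l$ in $G_l-X_l$ whose rays have gain $1$, through unspoiled trees. Apply
Lemma~\ref{lem:potential} to $(G_l-X_l,A_l\setminus X_l)$. Either one of these rays or $R$
is inconsistent. We obtain a bad path in $G_l-X_l$, and Lemma~\ref{lem:pack} enlarges the
$l$th family. Thus the process stops after a bounded number of rounds.

It remains to test consistency when $G$ is unbreakable. Let $K$ be a component of the untied
vertices of $G-X$. Its at most two neighbours in $G-X$ miss the model of some edge at a
centre in $A$. This model lies outside $K$ and has more than $s$ vertices. Hence $|K|\le s$.
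We can therefore list all paths with tied ends and untied interior in linear time.
\end{proof}

\subsection{Routing through a hub}
Let $X$ contain the terminals of a pattern $\Pi$, and fix a hub of order $N$ in
$G'\coloneqq G-X$. For $Z\subseteq V(G')$ with $|Z|<N$, the hub sets missed by $Z$ lie in one
component $Q(Z)$ of $G'-Z$. We say that $Z$ \defn{cuts off} every set disjoint from $Q(Z)$.
A set is \defn{free} if no set with fewer vertices cuts it off. The following variant
of~\cite[(5.3)]{RSXIII} is proved as in~\cite[Lemma~7.1]{Huynh}.

\begin{lemma}\label{lem:private}
Let $S$ be free, with $p\coloneqq|S|$ and $3p<N$. There are $p$ disjoint paths starting in
$S$ that together meet at most $2p$ hub sets. Each of them ends in a hub set met by no other path.
\end{lemma}
\begin{proof}
We use only that the hub sets are disjoint, connected and pairwise adjacent, and we induct
on $|V(G')|$. Suppose $Z$ and $Z'$ have size $p$ and cut off $S$. The neighbourhoods of
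$Q(Z)\cap Q(Z')$ and $Q(Z)\cup Q(Z')$ both cut off $S$, and their sizes sum to at most $2p$.
So both have size $p$. Hence we may choose $Z$ with $Q(Z)\subseteq Q(Z')$ for all such $Z'$.

If a hub set in $Q(Z)$ contains an edge, contract it. A smaller set cutting off $S$ in the
new graph would lift to some $Z'$ containing both ends of the edge, which is impossible. So
$S$ stays free and induction applies. Otherwise all hub sets missed by $Z$ are single
vertices. By Menger's theorem there are $p$ disjoint paths from $S$ to these vertices, with
no such vertex in their interiors. There are at most $p$ other hub sets.
\end{proof}

A \defn{certificate} consists of a free set $S\subseteq B$ with $3|S|<N$ and a realization
of $\Pi$ in $G-Q(S)$ in which jumps are allowed. A \defn{jump} goes from $u\in S$ to $v\in S$
and has any gain $g$ with $\omega(u)g=\omega(v)$.

\begin{lemma}\label{lem:certificate}
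Suppose $N>12|X|$.
\begin{enumerate}
\item Every realization $P$ of $\Pi$ gives a certificate with $|S|\le4|X|$ and the same edges
at $X$. Let $W_0$ be the set of vertices of $G'$ joined to $X$ by an edge of $P$. Each vertex
of $S$ lies in $W_0$ or is adjacent to a component of $G'-S-Q(S)$ that meets $W_0$.
\item Every certificate gives a realization with the same edges at $X$ that meets at most
$3|S|$ hub sets. For bounded $N$ it can be found in quadratic time.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $W$ consist of $W_0\cap B$ and the neighbours of the components of $G'-B$ that
meet $W_0$. Then $W\subseteq B$ and $|W|\le4|X|$. Choose a smallest set $S$ that cuts off
$W$, and subject to this make $Q\coloneqq Q(S)$ minimal. A smaller set cutting off $S$ would
cut off $W$, so $S$ is free. Each vertex of $S$ has a neighbour in $Q$.

Suppose a component $K$ of $G'-B$ meets $S$. Since $Q$ is connected and meets $B$, it
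contains a neighbour $v$ of $K$. If it contains every neighbour of $K$, then $S\setminus K$
cuts off $W$. Otherwise $(S\setminus K)\cup\{v\}$ cuts off $W$ and has a smaller component in
place of $Q$. Both are impossible, so $S\subseteq B$.

The set $Q$ misses $W$, and hence misses the components of $G'-B$ that meet $W_0$. So it
misses $W_0$. Every passage of $P$ through $Q$ therefore has both ends in $S$, and we replace
it by a jump. By minimality each vertex of $S$ lies in $W$ or is adjacent to a component of
$G'-S$ meeting $W$. The definition of $W$ gives the last assertion of (1).

For (2), merge consecutive jumps and take the paths of Lemma~\ref{lem:private}. Assign to
each jump $uv$ a private hub set $H_i$ missed by these paths. Follow the path from $u$, and
continue through its final hub set and $H_i^-$ to $u_i$. Join $v$ to $v_i$ in the same way
through $H_i^+$. The gadget completes these to $|\Lambda|$ paths from $u$ to $v$ with distinct
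gains. All are consistent, and exactly $|\Lambda|$ elements $g$ satisfy
$\omega(u)g=\omega(v)$. So one of them has the gain of the jump. Its interior avoids $S$ and
meets $Q(S)$, so it lies in $Q(S)$. The paths for different jumps are disjoint. To find them,
try all assignments of gadgets to jumps and solve an ordinary disjoint paths problem.
\end{proof}

\begin{lemma}\label{lem:cliquedelete}
For every $z$ there is a bounded $t$ with the following property. If $G$ has a $K_t$ minor
and $|T|\le z$, then some vertex outside $T$ can be deleted without changing which patterns
with terminals in $T$ are realizable. In particular, a graph with a vital linkage of order
at most $z/2$ has no $K_t$ minor.
\end{lemma}
\begin{proof}
Let $\pi$ bound the number of patterns, and apply Lemma~\ref{lem:hub} with $y=12\pi$. By
Lemma~\ref{lem:certificate} each realizable pattern has a realization meeting at most
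$12|X|$ hub sets. Some hub set is missed by all these realizations.
\end{proof}

\subsection{Unbreakable graphs}
\begin{lemma}\label{lem:unbreakable}
For every $k$ there is a bounded $c\ge k$ such that for every $s$ there is a bounded $t$ with
the following property. In $(s,c)$-unbreakable graphs with a $K_t$ minor, a realization of a
pattern of order at most $k$ can be found in quadratic time if one exists.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:hub} to the terminals with $z=2k$ and $y=24$, and put $c\coloneqq9a+2$.
We search for a certificate. All neighbourhoods below are taken in $G'=G-X$, and we write
$\operatorname{N}(Y)$ for the neighbourhood of a set $Y$. A vertex is \defn{low} if it has at
most $s+c$ neighbours and \defn{high} otherwise. Distances between low vertices are measured
along paths of low vertices.

For $|Z|\le8|X|$ put $U(Z)\coloneqq V(G')\setminus(Z\cup Q(Z))$. The hub sets have more than
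$s$ vertices, so $U(Z)$ has at most $s$ vertices, all low. It follows that a set $S$ with
$|S|\le8|X|$ is not free exactly when there is a set $Y$ of at most $s$ low vertices with
\begin{equation}\label{eq:hall}
 |\operatorname{N}(Y)\setminus S|<|Y\cap S|.
\end{equation}
Indeed, if a smaller set $Z$ cuts off $S$, take $Y=U(Z)$. Conversely
$\operatorname{N}(Y)\cup(S\setminus Y)$ cuts off $S$. We may assume that each component of
$Y$ meets $S$.

Put $\rho\coloneqq(2s+1)(s+4a+1)$. The \defn{ball} of $y$ consists of the last vertices of
the paths in $G'$ from $y$ of length at most $\rho$ whose other vertices are low. Balls have
bounded size, and a low vertex lies in boundedly many of them. List each ball as a tuple
starting with its centre. Its \defn{type} records the labelled graph induced on $X$ and the
tuple, together with lowness, membership of $B$ and the values of $\omega$. Tuples of one
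type form a \defn{sunflower} if they agree in some positions and all their other entries are
distinct.

For a large bounded $m$, greedily \defn{mark} a maximal family of balls containing no
sunflower with $m+1$ members. By the sunflower lemma~\cite{ER} boundedly many balls are
marked. Call an edge between $X$ and $G'$ \defn{good} if it has an end in a marked ball. We
claim that a realizable pattern has a realization in which all such edges are good.

Take a realization with the fewest edges that are not good, and suppose it uses such an edge
$e$ with end $y\notin X$. Take its certificate from Lemma~\ref{lem:certificate}(1) and put
$U\coloneqq U(S)$. The ball of $y$ is unmarked, so it forms a sunflower with $m$ marked balls.
By the choice of $m$, there is a type-preserving bijection $\theta$ from it to a marked ball
with two properties. It moves $y$ and every low vertex. The image of each moved vertex lies
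outside all balls centred in $U\cup S$. Extend $\theta$ by the identity on $X$.

Let $K$ be the set of low vertices of $U\cup S$ that can be reached from $y$ by steps of
distance at most $2s+1$ between low vertices of $U\cup S$. It is empty if $y$ is high. Let
$K^+$ consist of $K$, $y$ and the high vertices of $S$ adjacent to $K$. By the choice of
$\rho$, the map $\theta$ preserves the whole neighbourhood of each low vertex within distance
$s$ of $K$. Put
\[
 U'\coloneqq(U\setminus K)\cup\theta(U\cap K),\qquad
 S'\coloneqq(S\setminus K)\cup\theta(S\cap K^+).
\]
Then $\operatorname{N}(U')\subseteq S'$ and $|U'|\le s$, so $U'$ misses $Q(S')$. In the
certificate replace $e$, the vertices of $K$ and the edges incident with $K$ by their images.
Keep the gains of the jumps. If a path now arrives at one of $h,\theta(h)$ and leaves from
the other, insert a jump of gain $1$ between them.

To see that $S'$ is free, suppose that $Y$ satisfies~\eqref{eq:hall} for $S'$. Let $Y_1$ be
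the union of the components of $Y$ meeting $\theta(K)$, and put $Y_2\coloneqq Y\setminus Y_1$.
Each component of $Y_2$ meets $S\setminus K$. By the definition of $K$, the sets
$\theta^{-1}(Y_1)$ and $Y_2$ are disjoint and nonadjacent. Their union $Y'$ has
$|Y'\cap S|\ge|Y\cap S'|$. Map $v\in\operatorname{N}(Y')\setminus S$ to itself if
$v\in\operatorname{N}(Y_2)$, and to $\theta(v)$ otherwise. The sets $S$ and
$\operatorname{N}(Y_2)$ contain no image of a moved vertex. So this is an injection into
$\operatorname{N}(Y)\setminus S'$. Thus $Y'$ satisfies~\eqref{eq:hall} for $S$, a contradiction.

We have a new certificate, and Lemma~\ref{lem:certificate}(2) gives a realization with fewer
edges that are not good. This proves the claim.

By the claim and Lemma~\ref{lem:certificate}(1), it suffices to consider sets $S$ inside the
balls whose centres lie in marked balls. There are boundedly many such sets. For each of them
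test freeness by~\eqref{eq:hall}, and search the bounded graph $G-Q(S)$ exhaustively. Then
apply Lemma~\ref{lem:certificate}(2).
\end{proof}

\section{Vital linkages}\label{sec:vital}
\subsection{Chord diagrams}
A \defn{diagram} is a finite linearly ordered set of points with a matching, whose pairs are
called \defn{chords}. A chord is \defn{short} if its ends are consecutive. It \defn{leaves}
an interval if exactly one of its ends lies there. An interval is \defn{$d$-shallow} if fewer
than $d$ chords leave each of its subintervals. Two consecutive points form a \defn{break}
unless they lie on distinct chords whose other ends are also consecutive. An interval of
matched points without breaks is matched monotonically onto another interval. The two
intervals are disjoint, since otherwise their union would contain a short chord.

A \defn{join} deletes two consecutive points on distinct chords and merges those chords. A
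\defn{reduct} is obtained by joins and by deleting chords or unmatched points. A diagram is
\defn{$t$-rich} if some reduct has disjoint intervals $I_1,\ldots,I_t,J_1,\ldots,J_t$ with a
chord between $I_i$ and $J_j$ for all $i,j$. The case analysis below resembles that for grid
classes of permutations~\cite{HV}.

\begin{lemma}\label{lem:diagram}
Let $t\ge2$ and $d\coloneqq2t^2$. Suppose a diagram is not $t$-rich and has at most $e$ short
chords and at most $e$ unmatched points. If it has no $d$-shallow interval with $L$ points,
then its number of breaks is bounded in terms of $t,e,L$.
\end{lemma}
\begin{proof}
Put $q\coloneqq t^2$. A \defn{transaction} is a set of at least $q$ chords in which every
left end precedes every right end. It is a \defn{switch} if its last left end and its first
right end lie on different chords.

\smallskip
\emph{Claim 1. No reduct has many disjoint intervals that each contain a switch.}

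Otherwise we may assume that these switches have exactly $q$ chords and the same order type.
Regard the right ends of the first switch as a stack, with the rightmost on top. For
$2\le j\le q$, keep $j$ chords of the next switch, including the two named in the definition.
Join the top $j$ points of the stack to their left ends in nested pairs. Their right ends
become the new top $j$ points. This permutes the top $j$ positions of the stack by a fixed
permutation that moves position $j$. By induction on $j$, these permutations generate $S_q$.
Finally join the stack to the left ends of one more switch. We can thus obtain any bijection
between the left ends of the first switch and the right ends of the last. So the diagram is
$t$-rich, a contradiction.

\smallskip
Below we consider long homogeneous sequences of disjoint sets of chords, called
\defn{samples}, all with the same order type. Write $a_i$ for the copy of a chord $a$ in
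sample $i$. A chord is \defn{internal} if its ends lie in one block, and hence in one cluster.
Otherwise it is \defn{external}.

\smallskip
\emph{Claim 2. Suppose a block $X$ contains an end of an external chord $c$. Then no internal
chord of $X$ is crossed by a chord of its own sample. All external chords with an end in $X$
lead to the same block, and they match their ends monotonically.}

Suppose not. We first create two crossing chords inside $X$, using three consecutive samples
and joins outside $X$. Two crossing internal chords need no joins. If an external chord $b$
crosses an internal chord $a$, join the far ends of $b_1,b_2$. The new chord crosses $a_1$.
If external chords $a,b$ lead to different blocks, join the far ends of $a_1,a_2$ and those
of $b_1,b_2$. In the remaining case $a,b$ lead to one block $Y$. Reading each block in the
order of its clusters, we see $a_1,b_1,a_2,a_3$ in $X$ and $b_1,a_1,a_2,a_3$ in $Y$. In $Y$
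join $a_1$ to $a_2$ and then $b_1$ to $a_3$.

Now take the copies of $c$ in the $q$ preceding and the $q$ following samples, and join their
far ends in nested pairs. This gives $q$ nested chords around the two crossing chords, and
hence a switch. Disjoint stretches of $2q+3$ samples give switches in disjoint intervals,
contrary to Claim~1.

\smallskip
\emph{Claim 3. There are not many disjoint intervals that each contain a transaction.}

Suppose there are. Discard those containing a short chord, an unmatched point or a switch.
In each remaining interval a transaction of $q$ chords has an innermost chord. Choose an
inclusion-minimal chord $a$ within it, possibly that chord itself. Some point lies between
the ends of $a$, and its chord $b$ crosses $a$. The transaction together with $a,b$ is a
switch. Take it as a sample. Each chord lies in at most two samples, so we can pass to a
homogeneous sequence of disjoint samples. The points in the given intervals lie in one block.
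By Claim~2 the chord $b$ is internal. So each sample lies in one cluster, contrary to Claim~1.

\smallskip
\emph{Claim 4. There are not many disjoint intervals that each contain a chord.}

Suppose there are. By merging and discarding intervals, we may assume that each has at least
$L$ points and contains no short chord or unmatched point. As before, each contains a chord
$a$ crossed by a chord $b$. Each also has a subinterval left by $2q$ chords. Among these,
$q$ leave on the same side and form a transaction. Take $a,b$ and the transaction as a
sample, and pass to a homogeneous sequence. By Claim~2 the block containing $a$ has no
external chord. So each transaction lies in one cluster, contrary to Claim~3.

\smallskip
Finally suppose there are many breaks. Discard those involving a short chord or an unmatched
point. Take the two chords $a,b$ at each break as a sample, and pass to a homogeneous
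sequence. The points of the breaks lie in one block $X$. By Claim~4 all chords are external.
By Claim~2 the far ends of $a_i,b_i$ lie in one cluster of a block $Y$. They are not
consecutive in the diagram. So for all but $e$ samples, some chord $c_i$ has an end between
them. Add these chords and pass again to a homogeneous sequence. By Claim~4 the chord $c$ is
external. By Claim~2, applied to $Y$, its other end lies in $X$ between the ends of $a$ and
$b$. But those two points are consecutive.
\end{proof}

\subsection{Ladders}
Let $P$ be a linkage. A \defn{ladder} with $N$ rows and $M$ columns consists of disjoint
subpaths $R_1,\ldots,R_N$ of $P$, each directed from a \defn{left end} $\ell_i$ to a
\defn{right end} $r_i$, and disjoint edges $e_{c,i}\notin P$ for $1\le c\le M$ and
$1\le i<N$. The \defn{rung} $e_{c,i}$ joins $R_i$ to $R_{i+1}$. On each row the rungs occur
in the lexicographic order of $(c,i)$. The directions of the rows need not agree with those
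of $P$.

\begin{lemma}\label{lem:ladder}
There is a computable $N=N(\Gamma,k)$ such that no vital linkage of order at most $k$ has a
ladder with $N$ rows and $N$ columns.
\end{lemma}
\begin{proof}
For each $N$ the assertion is decidable. Indeed, we may delete all edges outside $P$ and the
ladder, and suppress nonterminal vertices of degree two, which leaves finitely many labelled
graphs. So it suffices to prove that $N$ exists. Suppose it does not. Then there are ladders
with arbitrarily many rows, and with as many columns as we wish in terms of the number of
rows. We consider only such ladders. Consecutive rows of one form another.

The \defn{diagram} of a ladder has the points $\ell_1,\ldots,\ell_N,r_N,\ldots,r_1$ in this
order. Deleting the edges and interiors of the rows from $P$ leaves paths between row ends,
which are the chords. It also leaves at most $2k$ \defn{tails} from row ends to terminals,
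which give the unmatched points.

A \defn{staircase} runs from some $\ell_i$ to some $r_j$, always moves forwards on rows, and
changes rows monotonically. For increasing maps $\varphi,\psi$ from one ordered set to the
rows, there are disjoint staircases from $\ell_{\varphi(i)}$ to $r_{\psi(i)}$. Use a fresh
column for each change of row. First move the paths with $\psi(i)>\varphi(i)$, in decreasing
order of $i$, and then move the others in increasing order.

More generally, any noncrossing family of disjoint sets of points extends to disjoint
connected subgraphs of the ladder. Join consecutive left points of each set through private
columns near the left ends, taking the closest pairs first. Do the same on the right. Then use
staircases for the sets that meet both sides. The joins and the intervals in the definition
of richness form a noncrossing family. So a $t$-rich diagram gives a $K_{t,t}$ minor, and
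hence a $K_t$ minor. By Lemma~\ref{lem:cliquedelete} we can fix $t$ so that no diagram is
$t$-rich. Put $d\coloneqq2t^2$.

The points $\ell_N,r_N$ do not form a chord. Any other short chord, together with the parts
of its two rows as far as the second column from its side, spans a $1$-piece containing a
cycle. These pieces are disjoint for chords on the same side. So the number of short chords
is bounded by Lemma~\ref{lem:pieces}.

We next show that the lengths of $d$-shallow intervals are bounded above. Otherwise there are
arbitrarily long ones on one side, say the left. Pass to the ladder on the rows of such an
interval. Only the chords that left the interval change at its points. So in the new diagram
fewer than $2d$ chords leave each interval of left points, and fewer than $d$ chords join the
two sides. Apply Lemma~\ref{lem:diagram} to the right points alone, regarding those matched
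to the left as unmatched. As the ladder grows, we obtain arbitrarily long intervals $I$ of
right points that are either $d$-shallow in this diagram or free of breaks.

Split $I$ into many long subintervals. For each one, let $Y$ be its set of rows. If $I$ is
free of breaks, add the rows of the subinterval matched to it. In both cases fewer than $4d$
chords have exactly one end on a row of $Y$. So the rows of $Y$ and the chords between them
form at most $2d+k$ subpaths of $P$. The resulting $(2d+k)$-pieces are disjoint. Each contains
a large ladder and so has large pathwidth. This contradicts Lemma~\ref{lem:pieces}.

Lemma~\ref{lem:diagram} now gives one bound on the number of breaks in all our diagrams. Cut
each diagram at its breaks and between $\ell_N$ and $r_N$. If that pair is not a break, also
cut between the two points matched to it. The resulting intervals each lie on one side, and
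their number has a uniform bound. Each is an unmatched point or is matched monotonically onto
another of the intervals.

It remains to take account of the gains. Let $\alpha(v)$ be the gain along a row from its
left end to $v$. For a rung with ends $v\in R_i$ and $v'\in R_{i+1}$, put
\[
 g_i\coloneqq\alpha(v)\gamma(vv')\alpha(v')^{-1},\qquad
 h_i\coloneqq\alpha(v')\gamma(v'v)\alpha(v)^{-1}.
\]
By discarding columns we may assume that these do not depend on the column. A staircase from
$\ell_i$ to $r_j$ has gain $g_i\cdots g_{j-1}\gamma(R_j)$ if $i\le j$, and
$h_{i-1}\cdots h_j\gamma(R_j)$ if $i\ge j$. Give $R_i$ the \defn{colour}
$(g_1\cdots g_{i-1},\ h_{i-1}\cdots h_1,\ \gamma(R_i))$. A staircase between two rows of the
same colour then has the same gain as those rows.

Take an infinite sequence of our ladders with strictly increasing numbers of rows. We may
assume that the following data agree throughout the sequence.
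\begin{itemize}
\item The gains of the numbered paths of the linkage, and which of them meet the ladder.
\item The number of intervals on each side, and how they are paired and in which directions.
\item For each unmatched point, its position among the intervals, the name of its terminal,
the gain of its tail and the colour of its row.
\end{itemize}
For each pair of matched intervals write a word with one letter per chord. The letter records
the gain of the chord and the colours of the rows at its ends. By Higman's lemma~\cite{Higman}
there are an earlier ladder and a later ladder such that each word of the first is a
subsequence of the corresponding word of the second.

This embeds the first diagram in the second, preserving order, sides, chords, gains and
colours. Let $\ell_i$ and $r_i$ map to $\ell_{\varphi(i)}$ and $r_{\psi(i)}$. Join these images
by disjoint staircases. The $i$th staircase has the gain of row $i$ of the first ladder. Add
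the images of the chords, the tails and the paths that miss the second ladder. The result has
the ends of the second linkage and the gains of the first, so it is equivalent to the second.
It omits a chord, since the second diagram has more chords. This contradicts vitality.
\end{proof}

\subsection{Bounding the treewidth}
\begin{proof}[Proof of Theorem~\ref{thm:vital}]
By the grid theorem~\cite{RSV} it suffices to bound the height $h$ of a wall. Suppose $h$ is
large. Choose a labelled graph $G$ of least size that has a vital linkage $P$ of order at
most $k$ and a subgraph $W$ homeomorphic to a wall of height $h$. Then $G=P\cup W$, so its
maximum degree is at most five.

Call a vertex set \defn{$q$-small} if at most $q$ edges leave it and it contains fewer than
half of the branch vertices of $W$. It then contains a number of branch vertices bounded in
terms of $q$ alone. We claim that there is $\tau(q)$, bounded in terms of $\Gamma,k,q$, such
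that there is no strictly increasing chain of $\tau(q)$ sets that are $q$-small.

For a $q$-small set $Y$, form $\widehat Y$ from $G[Y]$ by adding the edges leaving $Y$, with
distinct numbered outer ends. Consider the patterns in $\widehat Y$ whose terminals are outer
ends or terminals of $P$. The \defn{type} of $Y$ records the following.
\begin{itemize}
\item The number of outer ends, and which terminals of $P$ lie in $Y$.
\item Whether each of these patterns has zero, one or several realizations, and which
pattern is realized by the part of $P$ in $\widehat Y$.
\item The part of $W$ in $\widehat Y$, up to homeomorphism fixing the outer ends.
\end{itemize}
The number of types is bounded in terms of $\Gamma,k,q$. If $Y\subsetneq Y'$ have the same
type, replace $\widehat{Y'}$ by $\widehat Y$ in $G$. The new graph still contains a wall of
height $h$, up to homeomorphism. It has exactly one realization of the pattern of $P$, and
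this realization is spanning. The new graph is smaller, so the claim follows.

All balls below are ordinary metric balls in the component of $G$ containing $W$. We show
that for each $j$ there is a radius $\rho_j$, bounded in terms of $\Gamma,k,j$, such that
every ball of radius $\rho_j$ has pathwidth at least $j$, provided that $h$ is large enough.
Take $\rho_0\coloneqq0$. Given $\rho_j$, let $\sigma$ be twice an upper bound on the number of
vertices in a ball of radius $2\rho_j$. By the claim, around any vertex $v$ some sphere of
radius between $\rho_j+1$ and $\rho_j+\tau(5\sigma)$ has more than $\sigma$ vertices. It
contains three vertices at pairwise distance greater than $2\rho_j$. Their balls of radius
$\rho_j$ are disjoint, and a shortest path from $v$ to one of them avoids the balls of the
other two. So any two of these balls are joined by a path avoiding the third. In a path
decomposition of width $j$, each of the three balls would contain a whole bag. The middle one
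of these bags would separate the other two balls, which is impossible. Thus we may take
$\rho_{j+1}\coloneqq2\rho_j+\tau(5\sigma)$.

Take $N$ from Lemma~\ref{lem:ladder}, and take $t$ from Lemma~\ref{lem:cliquedelete} with
$z=2k$. Choose $b$ so that every connected graph with more than $b$ vertices has a path on
$N$ vertices or a vertex with $t$ neighbours. As $h$ is large, there are many disjoint balls
of radius $\rho_{b+1}$. Order $V(G)$ along $P$ and pass to a homogeneous sequence of these
balls. We require that the order-preserving bijections between them are isomorphisms, and
that corresponding vertices lie on the same path of $P$. The blocks span disjoint subpaths of $P$.

Call two blocks \defn{adjacent} if an edge of a ball joins them. Such an edge is not in $P$,
and it has a copy in every ball. The graph on the blocks is connected. A path on $N$ blocks
gives a ladder with $N$ columns. To see this, direct the blocks in the order of their
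clusters and take $e_{c,i}$ from ball number $(c-1)N+i$. A block with $t$ neighbours gives a
$K_{t,t}$ minor, formed by these neighbours and $t$ of its own clusters. Both are excluded, so
there are at most $b$ blocks. The clusters of each ball therefore span a $b$-piece of
pathwidth greater than $b$. These pieces are disjoint, contrary to Lemma~\ref{lem:pieces}.
\end{proof}

\section{An irrelevant edge in a flat wall}\label{sec:flat}
A \defn{layering} of a graph, of \defn{depth} $m$, consists of vertex sets
$V_1\supseteq\dots\supseteq V_m$, paths $C_1,\ldots,C_m$ called \defn{rings}, and disjoint
paths called \defn{rails}. The ring $C_i$ lies in $V_i\setminus V_{i+1}$, where
$V_{m+1}\coloneqq\varnothing$. It contains every vertex of $V_i$ with a neighbour outside
$V_i$. An edge \defn{enters} $V_i$ if exactly one of its ends lies there. Each rail starts
outside $V_1$ and has exactly one edge entering each $V_i$. The \defn{level} of a vertex is
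the number of sets $V_i$ containing it. Levels of adjacent vertices differ by at most one.
Keeping only some of the indices gives another layering.

We use the flat wall theorem in the form of Sau, Stamoulis and Thilikos~\cite[Theorem~8]{SST}.
Given a $K_t$-minor-free graph $G$ and an odd integer $r\ge3$, their algorithm takes linear
time and has two possible outputs. One is a tree decomposition of $G$ of bounded width. The
other is a set $A$, of size bounded in terms of $t$ alone, and a flat wall of height $r$ in
$G-A$, with a tree decomposition of its compass of bounded width.

The compass contains the wall and attaches to the rest of $G-A$ only on the perimeter. It is
drawn in a disk, apart from subgraphs attached at no more than three points. Two disjoint paths
cannot both pass through such a subgraph. So, by the Jordan curve theorem, each of the nested
layers of the wall separates the next one from the perimeter. In the component of $G-A$
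containing the wall, let $V_i$ consist of the $i$th inner layer and the vertices that it
separates from the perimeter. Take a spanning path of that layer as $C_i$, and take parts of
vertical paths of the wall as rails. For large $r$ this gives a layering of $G-A$ with any
prescribed depth and number of rails, and $V_1$ lies in the compass.

The next lemma is a labelled analogue of the combing lemma of Golovach, Stamoulis and
Thilikos~\cite{GST}. We cannot prescribe the place where the linkage is combed.

\begin{lemma}\label{lem:comb}
For all $k,a$ there are bounded $w,m$ with the following property. Suppose $|A|\le a$ and
$G-A$ has a layering of depth $m$ with $w$ rails. Then every linkage in $G$ of order at most
$k$ is equivalent to a linkage $P$ such that, for some $i$, all edges of $P-A$ entering $V_i$
lie on rails.
\end{lemma}
\begin{proof}
Choose an equivalent linkage $P$ with the fewest edges outside the rings. Then $P'\coloneqq P-A$
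has order at most $k+a$. Let $H$ be the union of $P'$ and the rings. By minimality, an
equivalent linkage in $H$ has the same edges outside the rings as $P'$. The symmetric
difference is an even subgraph of a forest, so it is empty. Delete the parts of the rings that
do not lie between vertices of $P'$, and suppress the remaining vertices outside $P'$. This
makes $P'$ vital. By Theorem~\ref{thm:vital} we can choose $w$ so that $H$ has treewidth less
than $w-1$. Then no $w$ disjoint subpaths of $P'$ all meet the same $w$ rings, since they
would give a bramble of order $w$.

For an interval $J$ of levels, a \defn{crossing} of $J$ is a subpath of $P'$ that joins its two
extreme levels and has all internal vertices strictly between them. Let $\nu(J)$ count the
crossings. They have disjoint interiors, so $\nu(J)<w$ if $J$ has length at least $w+1$. Also
$\nu(J')\ge\nu(J)$ for $J'\subseteq J$.

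Let $q$ be large, and choose an interval of length $(w+1)q^w$ that contains the level of no
terminal of $P'$. Divide it into $q$ equal parts. If some part has more crossings, pass to
that part and repeat. After fewer than $w$ steps we have levels $x_0<\dots<x_q$, at least $w+1$
apart, such that $J\coloneqq[x_0,x_q]$ and all parts $J_j\coloneqq[x_j,x_{j+1}]$ have the same
number $r<w$ of crossings.

Take the interiors of the crossings of $J$ as tracks, directed towards higher levels. Each
crossing of $J$ contains exactly one crossing of each part, and the parts have no other
crossings. It stays below level $x_{j+1}$ before its crossing of $J_j$, and above level $x_j$
afterwards. Moreover, every vertex of $P'$ with level in $[x_1,x_{q-1}]$ lies on a track.
Indeed, following $P'$ from it leads to a crossing of $J_0$ or $J_{q-1}$. If $r=0$ we are done.

For $j=1,6,11,\ldots$ with $j+4<q$, take the slab running from the start of the crossings of
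$J_j$ to the end of the crossings of $J_{j+3}$. It contains every vertex of $P'$ with level in
$[x_{j+1},x_{j+3}]$. Put $i\coloneqq x_{j+2}$ and choose $r$ rails. We construct a detour that
enters $V_i$ only by the edges of these rails.

Consider the union of the following three families. The first consists of the parts of the
slab before its tracks first reach level $i$. The second consists of the rings
$C_{x_{j+1}+1},\ldots,C_{i-1}$. The third consists of the parts of the chosen rails with
levels in $[x_{j+1},i-1]$. Deleting fewer than $r$ vertices leaves a member of each family
intact, and each of these rings meets all the tracks and rails. By Menger's theorem the union
contains $r$ disjoint paths from the first vertices of the slab to the outer ends of the rail
edges entering $V_i$. All their levels are below $i$.

Similarly join the inner ends of these edges to the last vertices of the slab, using only
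levels at least $i$. For this use the rails and rings with levels in $[i,x_{j+3}]$, and the
tracks from the start of their crossings of $J_{j+2}$. The resulting detour lies in the slab
and the levels $[x_{j+1},x_{j+3}]$. So the detours are disjoint, and Lemma~\ref{lem:exchange}
gives an equivalent linkage using at least one of them.
\end{proof}

\begin{lemma}\label{lem:irrelevant}
Let $G$ be $K_t$-minor-free and let $T$ have at most $z$ vertices. In linear time one can find
either a tree decomposition of $G$ of bounded width, or an edge whose deletion does not change
which patterns with terminals in $T$ are realizable.
\end{lemma}
\begin{proof}
Let $a$ bound the size of the set $A$ in the flat wall theorem. Take $w_1,m_1$ from
Lemma~\ref{lem:comb} for $(z,a)$, and $w_2,m_2$ for $(z+a+w_1,a)$. Let $\pi$ be $m_1$ times the
number of patterns on $z+a+w_1$ vertices. We may assume that we have a layering of $G-A$ of
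depth $m_1+\pi m_2+1$ with $\max\{w_1,w_2\}+1$ rails, and a tree decomposition of $G[V_1]$ of
bounded width.

For $i\le m_1$ put $G_i\coloneqq G[V_i\cup A]$. Let $D_i$ consist of $A$, $T\cap V_i$ and the
inner ends of the edges by which the first $w_1$ rails enter $V_i$. For $j>m_1$ let $e_j$ be
the edge by which the last rail enters $V_j$. Fix a pattern with terminals in $D_i$ that is
realizable in $G_i$. Fewer than $m_2$ of the edges $e_j$ lie in all its realizations in $G_i$.
Otherwise Lemma~\ref{lem:comb}, applied in $G_i$ to the corresponding sets $V_j$ and the first
$w_2$ rails, would give a realization avoiding one of them. Hence there is an edge $e_j$ such
that $G_i$ and $G_i-e_j$ realize the same patterns on $D_i$, for every $i\le m_1$. The graphs
$G_i$ have bounded treewidth, so we can find it in linear time.

Consider a realizable pattern with terminals in $T$. By Lemma~\ref{lem:comb} it has a
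realization whose part in some $G_i$ has all its terminals in $D_i$. The rest of the
realization meets $G_i$ only in these terminals. Replace this part by an equivalent linkage
in $G_i-e_j$.
\end{proof}

\section{The algorithm}\label{sec:algorithm}
Fix $\Gamma$ and $k$, and take $c$ from Lemma~\ref{lem:unbreakable}. For each $s$ we can now
solve instances of order at most $k$ on $(s,c)$-unbreakable graphs in quadratic time. Search
for a $K_t$ minor, with $t$ as in that lemma, and apply the lemma if there is one. Otherwise
the graph has $O(|V(G)|)$ edges. Delete edges by Lemma~\ref{lem:irrelevant} until we have a
tree decomposition of bounded width.

A \defn{boundaried graph} $(G,D)$ is a labelled graph with a list $D$ of at most $2c$ distinct
vertices. A \defn{test} consists of a labelled union of disjoint paths on $D$ and at most $2k$
new vertices, together with a pattern of order at most $k$ on these vertices. The graph
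\defn{passes} the test if the pattern is realizable after these paths are added to $G$. Its
\defn{profile} is the set of tests that it passes. The number of tests is bounded.

Suppose we glue a graph to $G$ along $D$, and consider a pattern of order at most $k$ with no
terminal in $V(G)\setminus D$. The part of a realization outside $G$ is a subdivision of the
paths of a test. So realizability depends on $(G,D)$ only through its profile.

\begin{lemma}\label{lem:representatives}
From $\Gamma$ and $k$ one can compute a list containing one boundaried graph of every profile
that occurs.
\end{lemma}
\begin{proof}
The profile of $(G,D)$ is determined by the realizable patterns with terminals in $D$. Take a
minimal subgraph containing $D$ that realizes the same patterns. By
Lemmas~\ref{lem:cliquedelete} and~\ref{lem:irrelevant} it has bounded treewidth. Having a given
profile is expressible in monadic second-order logic, and satisfiability in this logic is
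decidable over graphs of bounded treewidth~\cite{Courcelle}. So we can determine which profiles
occur, and then search for a graph with each of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s_0$ be the largest number of vertices in a graph on this list, and put
$s_1\coloneqq c+s_0\bigl(c+2^c(2s_0+2)\bigr)$. Call a separation \defn{useful} if it has order
at most $c$ and more than $s_0$ vertices strictly on each side. We first show how, in linear
time, to find a useful separation or conclude that $G$ is $(s_1,c)$-unbreakable.

Korhonen~\cite{Korhonen} computes a $(c+1)$-lean tree decomposition in linear time. Its
adhesion is at most $c$. For every bag, each separation of order at most $c$ has a side
containing at most $c$ vertices of that bag. Suppose no edge of the tree gives a useful
separation. Then there is a bag $Y$ such that every component of $G-Y$ has at most $s_0$
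vertices and at most $c$ neighbours. Sort the components by their neighbourhoods. If $2s_0+2$
of them have the same neighbourhood, we have a useful separation. Otherwise take any
separation of order at most $c$, and a side containing at most $c$ vertices of $Y$. Each
component of $G-Y$ meeting this side either meets the separator or has all its neighbours
among those vertices. So at most $s_1$ vertices lie strictly on this side.

We compute the profile of $(G,D)$ recursively, with a realization for each test passed. If we
find no useful separation, then adding any test gives an $(s_1+2k,c)$-unbreakable graph, and we
solve every test directly. Otherwise let $(V_1,V_2)$ be useful, where $V_1\setminus V_2$
contains at most $c$ vertices of $D$. Put $D_1\coloneqq V_1\cap(D\cup V_2)$, so that
$|D_1|\le2c$. Compute the profile of $(G[V_1],D_1)$, and replace this boundaried graph by the
listed graph with the same profile. This preserves the profile of $(G,D)$. Recurse on the
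resulting graph. Its realizations lift to $G$ in linear time, using those stored for $G[V_1]$.

The two recursive calls each have more than $s_0$ vertices, and together they have at most
$|V(G)|+s_0$. Consider the number of vertices minus $s_0+1$. This quantity stays nonnegative,
and its total falls at every split. So there are at most $|V(G)|$ splits, each taking linear
time. Each split increases the total size by a bounded amount. Hence the graphs solved directly
have total size $O(n)$, and each has at most $|V(G)|$ vertices. The whole computation is
quadratic. Start with the terminals as $D$, and read off the test with no edges and the given
pattern. All the bounds used are computable from $\Gamma$ and $k$, and there are finitely many
groups of each order.
\end{proof}

\section*{AI Declaration}
The proofs and text of this paper were produced by an AI system. They have not been checked by
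a human referee.

\end{document}
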